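\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{MainTheorem}{Main Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Discussion}[Theorem]{Discussion}
\numberwithin{equation}{section}

\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Solid algebras and big Cohen-Macaulay algebras]
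{Solid algebras and big Cohen-Macaulay algebras in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebra over a complete local domain $R$ is solid if it has a nonzero $R$-linear map to $R$. Hochster showed that an algebra which maps to a big Cohen-Macaulay algebra is solid, and asked whether the converse holds in positive characteristic. We prove that the converse fails over every complete local domain of dimension at least three, in every characteristic. The counterexample is given by three explicit equations and contains $R$ as a direct summand. Fontaine rings and Witt vectors turn it into a perfectoid counterexample in mixed characteristic. In the other direction, we prove that big Cohen-Macaulay algebras are solid uniformly over the completed local rings of an excellent domain of finite dimension. In positive characteristic the argument produces completely stable big test elements for every such domain.
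\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm)$ be a Noetherian local ring. A \textit{big Cohen-Macaulay $R$-algebra} is an $R$-algebra $B\neq\fm B$ on which some system of parameters of $R$ is a regular sequence. The classical way to find one is to start from an auxiliary algebra and to enlarge it until all relations on the parameters become trivial. Shimomoto \cite{Sh} followed this plan in mixed characteristic. He built an algebra out of the Fontaine ring of the absolute integral closure $R^+$, and was left with the problem of deciding whether it maps to a big Cohen-Macaulay algebra. The existence of big Cohen-Macaulay algebras has since been settled by Andr\'e \cite{An}, and Bhatt \cite{Bh} proved that the $p$-adic completion of $R^+$ is one. These theorems leave the underlying problem open: which algebras can be mapped to a big Cohen-Macaulay algebra?

\begin{Definition}
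An $R$-algebra is a \textit{seed} \cite{Die} if it has an $R$-algebra map to a big Cohen-Macaulay $R$-algebra. An algebra $S$ over a domain $R$ is \textit{solid} \cite{Ho94} if $\Hom_R(S,R)\ne0$.
\end{Definition}

Over a complete local domain every seed is solid. The following question goes back to \cite{Ho94}; see also \cite{Die}.

\begin{Question}[Hochster]
Let $R$ be a complete local domain of characteristic $p>0$. Is every solid $R$-algebra a seed?
\end{Question}

There was good evidence for an affirmative answer. Hochster \cite{Ho94} proved it in dimension at most two. He also proved it in every dimension for algebras defined by finitely many linear equations. This is his theorem that tight closure agrees both with solid closure and with contraction from big Cohen-Macaulay algebras. Dietz \cite{Die} showed that seeds in characteristic $p$ are stable under tensor products and under base change between complete local domains, as solid algebras are. In equal characteristic zero, a computation of Roberts \cite{Ro} gives a solid algebra which is not a seed. That algebra is defined by one linear equation, so by Hochster's theorem no example of its kind exists in characteristic $p$.

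We answer the question in the negative. For elements $x_1,x_2,x_3$ of a ring $R$, let $S_R$ be the $R$-algebra with nine generators $a_i,b_i,s_i$ $(1\le i\le3)$ and the relations
\begin{equation}\label{system}
\begin{aligned}
x_1^3a_1+x_2^3a_2+x_3^3a_3&=0,\\
x_1^3b_1+x_2^3b_2+x_3^3b_3&=0,\\
x_1^6s_1+x_2^6s_2+x_3^6s_3+x_1^3x_3^3a_3b_1&=(x_1x_2x_3)^5.
\end{aligned}
\end{equation}

\begin{MainTheorem}
Let $(R,\fm)$ be a Noetherian local ring of dimension at least three.
\begin{enumerate}
\item[$\mathrm{(1)}$] If $x_1,x_2,x_3$ is part of a system of parameters, then $R\to S_R$ is pure and $S_R$ is not a seed. If $R$ is a complete domain, then $R$ is a direct summand of $S_R$, so that $S_R$ is solid.
\item[$\mathrm{(2)}$] Let $R$ be a complete domain of residue characteristic $p>0$. Then there is an $R^+$-algebra $C$ which is solid over $R$ and is not a seed, such that $R^+/p^nR^+\to C/p^nC$ is pure for all $n$. It is perfect if $R$ has characteristic $p$, and perfectoid if $R$ has mixed characteristic.
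\end{enumerate}
\end{MainTheorem}

Thus solid algebras and seeds over a complete local domain coincide exactly when its dimension is at most two.

Our second result strengthens the implication that does hold. A big Cohen-Macaulay algebra has a linear form with nonzero value at $1$. We show that this value can be prescribed in advance, independently of the algebra and of the point at which the ring is completed.

\begin{MainTheorem}
Let $R$ be an excellent domain of finite Krull dimension, and let $0\ne c\in R$ be such that $R[1/c]$ is regular. There is an integer $N$ with the following properties.
\begin{enumerate}
\item[$\mathrm{(1)}$] Let $\cO$ be the completion of any local ring of $R$. Let $B$ be a big Cohen-Macaulay $\cO$-algebra such that $B/\fq B$ is solid over $\cO/\fq$ for each minimal prime $\fq$ of $\cO$. (This is automatic if $\cO$ is a domain, for instance if $R$ is normal.) Then some $\cO$-linear map $B\to\cO$ sends $1$ to $c^N$.
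\item[$\mathrm{(2)}$] If $R$ has characteristic $p>0$, then $c^N$ is a completely stable big test element for tight closure.
\end{enumerate}
\end{MainTheorem}

The existence of test elements in excellent domains is a problem of Hochster and Huneke. They solved it for $F$-finite rings and for algebras essentially of finite type over an excellent local ring; see \cite{HH94}. Further cases are due to Aberbach \cite{Ab} and Sharp \cite{Sha}, among others. For one complete ring of mixed characteristic and perfectoid algebras $B$, results in the direction of (1) appear in \cite{MSTWW}. We know of no earlier proof of Main Theorem 2. However, it follows quickly from the deep results collected in Theorem \ref{inputs}, and part (2) may have been observed by others.

The difficult point in Main Theorem 1 is purity. We solve \eqref{system} in a ring of invariants of the Heisenberg group and compute part of the local cohomology of that ring. The obstructions which arise are additive characters of the group. They vanish on two one-parameter subgroups for reasons of degree, and then on the center because it consists of commutators. The argument works over any coefficient ring, and it gives enough vanishing to pass to Witt vectors.

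\section{Preliminaries}

Rings are commutative with unity. A regular sequence is required to generate a proper ideal. Replacing the terms of a sequence by positive powers does not affect whether it is regular \cite[Tag 07DV]{St}. A big Cohen-Macaulay algebra is \textit{balanced} if every system of parameters is regular on it. The $\fm$-adic completion of a big Cohen-Macaulay algebra is balanced \cite[Corollary 8.5.3]{BH}, so every seed maps to a balanced one.

\begin{Theorem}[Hochster \cite{Ho94}]\label{solid}
Let $(R,\fm)$ be a complete local domain of dimension $d$. An $R$-algebra $S$ is solid if and only if $H^d_\fm(S)\ne0$. Every seed is solid. If $d\le2$, every solid algebra is a seed.
\end{Theorem}

If such a ring $R$ has residue characteristic $p>0$, then $R^+$ is a seed by \cite{HH92} and \cite{Bh}. In particular $H^d_\fm(R^+)\ne0$.

A ring map $R\to S$ is \textit{pure} if $M\to M\otimes_RS$ is injective for every $R$-module $M$. Purity is preserved by base change and can be checked at the maximal ideals of $R$. If a composite $R\to S\to S'$ is pure, then so is $R\to S$.

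\begin{Lemma}\label{pure}
Let $(R,\fm)$ be a Noetherian local ring, $E$ the injective hull of $R/\fm$, and $S$ an $R$-algebra. Put $K=\ker(E\to E\otimes_RS)$.
\begin{enumerate}
\item[$\mathrm{(1)}$] $R\to S$ is pure if and only if $K=0$.
\item[$\mathrm{(2)}$] If $R$ is complete, then $\{\varphi(1)\mid\varphi\in\Hom_R(S,R)\}=\operatorname{Ann}_RK$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) is in \cite[Lemma 2.1]{HH95}. For (2), apply $\Hom_R(-,E)$ to $0\to K\to E\to E\otimes S$. This gives the exact sequence $\Hom_R(S,R)\to R\to\Hom_R(K,E)$, whose first map is evaluation at $1$.
\end{proof}

The next results are used only for Main Theorem 2. We write $D^b(R)$ for the bounded derived category of finitely generated modules, and $\overline I$ for the integral closure of an ideal $I$.

\begin{Theorem}\label{inputs}
Let $R$ be an excellent domain of finite Krull dimension.
\begin{enumerate}
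\item[$\mathrm{(1)}$] \textup{(Aoki \cite{Ao})} There are $G\in D^b(R)$ and an integer $r$ such that every object of $D^b(R)$ is a direct summand of an iterated extension of $r$ objects, each a finite direct sum of shifts of $G$.
\item[$\mathrm{(2)}$] \textup{(Lyu \cite{Ly}; see \cite{Hi} for the henselian local case)} Some faithfully flat \'etale $R$-algebra has a dualizing complex.
\item[$\mathrm{(3)}$] \textup{(Ma, McDonald, R.G. and Schwede \cite{MMRS})} There is an integer $k$ such that $\overline{I^n}\subseteq I^{n-k}$ for all ideals $I$ of $R$ and all $n\ge k$.
\end{enumerate}
\end{Theorem}

\section{Three equations and the Heisenberg group}

We abbreviate $X_i=x_i^3$ and $\varepsilon=(x_1x_2x_3)^{-1}$, and we write $H^j_x$ for local cohomology with support in $(x_1,x_2,x_3)$. We begin with the reason why $S_R$ is not a seed.

\begin{Lemma}\label{obstruction}
Let $x_1,x_2,x_3$ be elements of a ring $B$ which form a regular sequence in every order. Then \eqref{system} has no solution in $B/x_1^6B$.
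\end{Lemma}

\begin{proof}
Lift a solution to elements $a_i,b_i,s_i$ of $B$. The first equation gives $X_3a_3\in(X_1,X_2)$, so $a_3\in(X_1,X_2)$. The second gives $X_1(b_1-X_1t)\in(X_2,X_3)$ for some $t\in B$, so $b_1\in(X_1,X_2,X_3)$. Hence $X_1X_3a_3b_1\in(X_1^2,X_2^2,X_3^2)$. The third equation now yields
$$
(x_1x_2x_3)^5\in(x_1^6,x_2^6,x_3^6).
$$
Cancelling $x_1^5$, $x_2^5$, $x_3^5$ in turn, we get $1\in(x_1,x_2,x_3)$, a contradiction.
\end{proof}

\begin{Discussion}
The first two equations in \eqref{system} define two classes in $H^1$ of the structure sheaf on the complement of $V(x_1,x_2,x_3)$. The third says that their cup product is the class of $\varepsilon$ in $H^2$. In a big Cohen-Macaulay algebra the two factors must vanish and their product must not. The topological model is a map of degree one from a torus to a sphere, which is injective on $H^2$ but zero on $\pi_2$. The Heisenberg group enters because its extension class is a cup product.
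\end{Discussion}

Fix any ring $\Lambda$ and let $A=\Lambda[x_1,x_2,x_3]$ be a polynomial ring. Put $A_i=A[1/x_i]$, $A_{ij}=A[1/x_ix_j]$ and $A_{123}=A[\varepsilon]$. Let
$$
P=A_{123}[u,v,w]
$$
be the polynomial ring in nine variables $u_i,v_i,w_i$ $(1\le i\le3)$. The Heisenberg group $H$ has the multiplication
$$
(\alpha,\beta,\gamma)(\alpha',\beta',\gamma')=(\alpha+\alpha',\ \beta+\beta',\ \gamma+\gamma'+\alpha\beta').
$$
Define an $A_{123}$-algebra map $\rho:P\to P[\alpha,\beta,\gamma]$ by
$$
\rho(u_i)=u_i+X_i\alpha,\qquad\rho(v_i)=v_i+X_i\beta,\qquad\rho(w_i)=w_i+X_iu_i\beta+X_i^2\gamma.
$$
Write $\rho_h$ for the substitution obtained by setting $(\alpha,\beta,\gamma)=h$, where the entries of $h$ are treated as scalars. A check on the variables shows that $\rho_h\rho_{h'}=\rho_{hh'}$. We call $f\in P$ \textit{invariant} if $\rho(f)=f$, and we denote rings of invariants by a superscript $H$. The automorphism $\theta=\rho_{(0,0,-\varepsilon)}$ of $P$ fixes every invariant element.

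Consider the following polynomial subrings of $P$:
\begin{align*}
P_1&=A_1[u,v,\ w_1,\ w_2,\ w_3+X_3^2\varepsilon],\\
P_2&=A_2[u,v,\ w_1,\ w_2,\ w_3],\\
P_3&=A_3[u,v,\ w_1-X_1^2\varepsilon,\ w_2,\ w_3].
\end{align*}
They satisfy $\rho(P_i)\subseteq P_i[\alpha,\beta,\gamma]$. We have $X_k^2\varepsilon\in A_{ij}$ when $\{i,j,k\}=\{1,2,3\}$, and
$$
\theta(P_1)=A_1[u,v,\ w_1-X_1^2\varepsilon,\ w_2-X_2^2\varepsilon,\ w_3].
$$
So we may define
\begin{equation}\label{overlaps}
\begin{gathered}
P_{12}=P_1[1/x_2]=P_2[1/x_1],\qquad P_{23}=P_2[1/x_3]=P_3[1/x_2],\\
P_{13}=P_3[1/x_1]=\theta(P_1)[1/x_3].
\end{gathered}
\end{equation}

\begin{Definition}
Let $T=T_\Lambda$ be the $A$-algebra $(P_1\cap P_2\cap P_3)^H$.
\end{Definition}

\begin{Lemma}\label{T}
\begin{enumerate}
\item[$\mathrm{(1)}$] $T[1/x_i]=P_i^H$ and $T[1/x_ix_j]\subseteq P_{ij}^H$.
\item[$\mathrm{(2)}$] The system \eqref{system} has a solution in $T$.
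\end{enumerate}
\end{Lemma}

\begin{proof}
(1): Let $g\in P_i^H$. Since $\theta(g)=g$, \eqref{overlaps} shows that $g\in P_j[1/x_i]$ for all $j$. Hence $x_i^mg\in T$ for large $m$. The other inclusions are clear.

(2): For $i<j$ put
$$
a_{ij}=X_ju_i-X_iu_j,\quad b_{ij}=X_jv_i-X_iv_j,\quad s_{ij}=X_j^2w_i-X_i^2w_j-X_ia_{ij}v_j.
$$
The elements $a_{ij}$ and $b_{ij}$ are visibly invariant, and
$$
\rho(s_{ij})-s_{ij}=X_iX_j\beta\,(X_ju_i-X_iu_j-a_{ij})=0.
$$
We have $X_1a_{23}-X_2a_{13}+X_3a_{12}=0$, and likewise for the $b_{ij}$. Moreover,
\begin{multline*}
X_1^2s_{23}-X_2^2s_{13}+X_3^2s_{12}+X_1X_3a_{12}b_{23}\\
=-X_1X_2v_3\,(X_1a_{23}-X_2a_{13}+X_3a_{12})=0.
\end{multline*}
So an invariant solution of \eqref{system} is
\begin{gather*}
(a_1,a_2,a_3)=(a_{23},-a_{13},a_{12}),\qquad(b_1,b_2,b_3)=(b_{23},-b_{13},b_{12}),\\
(s_1,s_2,s_3)=(s_{23},\ X_1^2X_3^2\varepsilon-s_{13},\ s_{12}).
\end{gather*}
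The $a_i$ and $b_i$ lie in all three rings $P_j$. Write $s_1,s_2,s_3$ as polynomials in the displayed generators of $P_j$. All coefficients then lie in $A$, except for the constant term of $s_j$. That term is $X_i^2X_k^2\varepsilon$ with $\{i,j,k\}=\{1,2,3\}$, and it lies in $A_j$. Hence the solution lies in $T$.
\end{proof}

We use two further structures on $P$. The first is the $\Z^2$-grading
\begin{gather*}
\deg x_i=(1,1),\quad\deg u_i=(0,3),\quad\deg v_i=(3,0),\quad\deg w_i=(3,3),\\
\deg\alpha=(-3,0),\quad\deg\beta=(0,-3),\quad\deg\gamma=(-3,-3).
\end{gather*}
The maps $\rho$ and $\theta$ preserve degrees, and $P_i$, $P_{ij}$ and $T$ are graded subrings.

The second is a filtration. Give \textit{weight} $0$ to $A_{123}$, weight $1$ to the $u_i$ and $v_i$, and weight $2$ to the $w_i$. Let $F_\ell\subseteq P$ consist of the polynomials of weight at most $\ell$, so that $F_{-1}=0$. Then
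\begin{equation}\label{unipotent}
(\rho-1)F_\ell\subseteq F_{\ell-1}[\alpha,\beta,\gamma],\qquad(\theta-1)F_\ell\subseteq F_{\ell-1}.
\end{equation}
Identify $F_\ell/F_{\ell-1}$ with the forms of weight $\ell$. Translating the $w_i$ by constants does not change leading forms. Hence the image of $P_i\cap F_\ell$ in $F_\ell/F_{\ell-1}$ is exactly the set of forms with coefficients in $A_i$. The same holds for $P_{ij}$ and $A_{ij}$.

\begin{Proposition}\label{key}
For every ring $\Lambda$ the following hold.
\begin{enumerate}
\item[$\mathrm{(1)}$] The map $H^3_x(A)\to H^3_x(T)$ is injective.
\item[$\mathrm{(2)}$] $H^2_x(T)$ vanishes in degree $(-n,-n)$ for every $n\ge1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We write the last two maps of the \v Cech complex as
$$
(g_1,g_2,g_3)\mapsto(g_1-g_2,\ g_2-g_3,\ g_3-g_1),\qquad(f_{12},f_{23},f_{13})\mapsto f_{12}+f_{23}+f_{13}.
$$
Fix $n\ge1$. Suppose that $f_{ij}\in T[1/x_ix_j]$ have degree $(-n,-n)$ and that
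$$
e:=f_{12}+f_{23}+f_{13}\in A_{123}.
$$
We claim that, after subtracting a coboundary of $T$, we can arrange that $f_{ij}\in A_{ij}$ for all $i<j$. This implies (1), since $H^3_x(A)$ lives in degrees $(-n,-n)$ with $n\ge3$. Taking $e=0$, it implies (2), since $H^2_x(A)=0$.

Let $\ell\ge0$. Call a triple of elements $g_i\in P_i$ of degree $(-n,-n)$ an \textit{$\ell$-approximation} if $\rho(g_i)-g_i\in F_\ell[\alpha,\beta,\gamma]$ for all $i$, and the elements
$$
r_{12}=f_{12}-g_1+g_2,\qquad r_{23}=f_{23}-g_2+g_3,\qquad r_{13}=f_{13}-g_3+\theta(g_1)
$$
lie in $F_\ell$. By \eqref{overlaps} we have $r_{ij}\in P_{ij}$. The zero triple is an $\ell$-approximation for large $\ell$. Let an $\ell$-approximation be given.

\textit{Step 1: we have $\rho(g_i)-g_i\in F_{\ell-1}[\alpha,\beta,\gamma]$.} Let $\chi_i$ be the class of $\rho(g_i)-g_i$ modulo $F_{\ell-1}[\alpha,\beta,\gamma]$. It is an element of $A_i[u,v,w][\alpha,\beta,\gamma]$ of degree $(-n,-n)$. Apply $\rho-1$ to $r_{12}$ and $r_{23}$. By \eqref{unipotent} and the invariance of the $f_{ij}$, we obtain $\chi_1=\chi_2=\chi_3$. Since $A_1\cap A_2=A$, this common value $\chi$ lies in $A[u,v,w][\alpha,\beta,\gamma]$.

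Let $h,h'$ be two triples of indeterminates. The identity
$$
\rho_{hh'}(g_i)-g_i=\rho_h\big(\rho_{h'}(g_i)-g_i\big)+\big(\rho_h(g_i)-g_i\big)
$$
and \eqref{unipotent} give $\chi(hh')=\chi(h)+\chi(h')$.

Every monomial in $x,u,v,w,\alpha$ has nonnegative second degree, so $\chi(\alpha,0,0)=0$. Every monomial in $x,u,v,w,\beta$ has nonnegative first degree, so $\chi(0,\beta,0)=0$. In $H$ we have
\begin{align*}
(\gamma,0,0)(0,1,0)&=(0,1,0)(\gamma,0,0)(0,0,\gamma),\\
(\alpha,\beta,\gamma)&=(0,\beta,0)(\alpha,0,0)(0,0,\gamma).
\end{align*}
The first identity gives $\chi(0,0,\gamma)=0$, and then the second gives $\chi=0$.

\textit{Step 2: if $\ell\ge1$, there is an $(\ell-1)$-approximation.} Specializing Step 1 at $(0,0,-\varepsilon)$, we find that $\theta(g_1)-g_1\in F_{\ell-1}$. As $e\in F_0$, it follows that
$$
r_{12}+r_{23}+r_{13}=e+\theta(g_1)-g_1\in F_{\ell-1}.
$$
So the classes of the $r_{ij}$ in $F_\ell/F_{\ell-1}$ form a \v Cech cocycle of the free $A$-module of forms of weight $\ell$. It is a coboundary because $H^2_x(A)=0$. Thus there are $k_i\in P_i\cap F_\ell$ of degree $(-n,-n)$ with
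$$
r_{12}\equiv k_1-k_2,\qquad r_{23}\equiv k_2-k_3,\qquad r_{13}\equiv k_3-k_1\pmod{F_{\ell-1}}.
$$
By Step 1 and \eqref{unipotent}, the triple $(g_i+k_i)$ is an $(\ell-1)$-approximation.

By descending induction there is a $0$-approximation $(g_i)$. Step 1 shows that the $g_i$ are invariant. Hence $\theta(g_1)=g_1$, and $g_i\in T[1/x_i]$ by Lemma \ref{T}. So $(r_{ij})$ differs from $(f_{ij})$ by a coboundary of $T$, and $r_{ij}\in P_{ij}\cap F_0=A_{ij}$. This proves the claim.
\end{proof}

\begin{Corollary}\label{universal}
For any ring $R$ and any $x_1,x_2,x_3\in R$, the map $R\to S_R$ is pure.
\end{Corollary}

\begin{proof}
By base change we may take $R=\Z[x_1,x_2,x_3]$. Put $S=S_R$. After inverting $x_i$ there is an algebra retraction, given by $s_i\mapsto(x_1x_2x_3)^5/x_i^6$ with all other generators sent to zero. It remains to check purity at the maximal ideals $\fn=(p,x_1,x_2,x_3)$. The injective hull of $R/\fn$ is
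$$
E=H^4_\fn(R)=\varinjlim_nH^3_x(R/p^nR),
$$
with transition maps induced by multiplication by $p$. Likewise $E\otimes S=\varinjlim_nH^3_x(S/p^nS)$. By Lemma \ref{T}, $S/p^nS$ maps to $T_{\Z/p^n}$. So Proposition \ref{key} shows that $H^3_x(R/p^nR)\to H^3_x(S/p^nS)$ is injective for every $n$. Now apply Lemma \ref{pure}.
\end{proof}

\section{Witt vectors and Fontaine rings}

In this section $\Lambda=\mathbb F_p$, and $A'\subseteq T'$ are the perfect closures of the domains $A\subseteq T$. For a perfect ring $Q$, let $W(Q)$ be its ring of Witt vectors, let $W_n(Q)=W(Q)/p^n$, and let $[t]$ be the Teichm\"uller lift of $t\in Q$. Purity modulo $p$ does not formally imply purity modulo $p^n$. The second part of Proposition \ref{key} is what allows us to lift it.

\begin{Proposition}\label{Witt}
The map $W_n(A')\to W_n(T')$ is pure for every $n\ge1$.
\end{Proposition}

\begin{proof}
The ring $T'=\bigcup_eT^{1/p^e}$ is graded by $\Z[1/p]^2$. Passing to the limit in Proposition \ref{key}, we see that $H^2_x(T')$ vanishes in degree $(-3,-3)$ and that the class of $\varepsilon$ in $H^3_x(T')$ is nonzero.

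The ring $W_n(T')$ is also graded. Its component of degree $\delta$ consists of the sums $\sum_{j<n}p^j[t_j]$ with all $t_j$ of degree $\delta$. Indeed, these sets are additive subgroups by the homogeneity of the Witt addition polynomials, and they decompose $W_n(T')$ by induction on $n$, using the exact sequences
$$
0\longrightarrow T'\xrightarrow{\ p^{n-1}\ }W_n(T')\longrightarrow W_{n-1}(T')\longrightarrow0.
$$
Let $x_i$ act as $[x_i]$. These are then exact sequences of graded $\Z[x_1,x_2,x_3]$-modules. By induction, $H^2_x(W_n(T'))$ vanishes in degree $(-3,-3)$ for every $n$. Therefore $p^{n-1}:H^3_x(T')\to H^3_x(W_n(T'))$ is injective in that degree, and the class of $p^{n-1}\varepsilon$ in $H^3_x(W_n(T'))$ is nonzero.

The ring $W_n(A')$ is the union of the polynomial rings
$$
L_e=(\Z/p^n)[x_1^{1/p^e},x_2^{1/p^e},x_3^{1/p^e}].
$$
The module $H^3_x(L_0)$ is the injective hull of $L_0/(p,x_1,x_2,x_3)$, and $p^{n-1}\varepsilon$ generates its socle. By Lemma \ref{pure}, $L_0\to W_n(T')$ is pure at this maximal ideal.

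Every other maximal ideal of $L_0$ omits some $x_i$. Sending the generators of $P_i$ to zero gives an $A$-algebra map $T\to A_i$. This induces a map $W_n(T')\to W_n(A')[1/x_i]$, whose target is a nonzero free $L_0[1/x_i]$-module. So $L_0\to W_n(T')$ is pure at these maximal ideals too.

The Frobenius automorphism of $W_n(T')$ carries $L_{e+1}$ onto $L_e$. Hence every $L_e\to W_n(T')$ is pure. Finally, for a $W_n(A')$-module $M$ we have
$$
M\otimes_{W_n(A')}W_n(T')=\varinjlim_eM\otimes_{L_e}W_n(T'),
$$
and $M$ injects into each term.
\end{proof}

We now pass to mixed characteristic by the method used in \cite{Sh}. Let $R$ be a complete local domain of mixed characteristic, and let $\widehat{R^+}$ be the $p$-adic completion of $R^+$. The \textit{Fontaine ring} $\bE=\bE(R^+)$ is the inverse limit of $R^+/pR^+$ under the Frobenius map. A compatible system of $p$-power roots of $y\in R^+$ defines an element $\langle y\rangle\in\bE$. Put $\vartheta=[\langle p\rangle]-p$. We need two standard facts; see \cite[Section 4]{Sh} and \cite[Theorem 3.10]{BS}.
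\begin{enumerate}
\item[(a)] There is an isomorphism $W(\bE)/(\vartheta)\simeq\widehat{R^+}$ sending $[\langle y\rangle^{1/p^e}]$ to $y^{1/p^e}$.
\item[(b)] If $Q$ is a perfect and $\langle p\rangle$-adically complete $\bE$-algebra, then $W(Q)/(\vartheta)$ is a perfectoid ring.
\end{enumerate}

\begin{Proposition}\label{untilt}
Let $y_1,y_2,y_3\in R^+$. There is a perfectoid $R^+$-algebra $C$ such that $R^+/p^nR^+\to C/p^nC$ is pure for all $n$, and such that \eqref{system}, with $x_i=y_i$, has a solution in $C/pC$.
\end{Proposition}

\begin{proof}
Map $A'$ to $\bE$ by $x_i\mapsto\langle y_i\rangle$. The ring $Q_0=T'\otimes_{A'}\bE$ and its $\langle p\rangle$-adic completion $Q$ are perfect. Put $C=W(Q)/(\vartheta)$. This is a perfectoid $R^+$-algebra.

Let $m=np^{n-1}$. The kernel of $W_n(Q)\to W_n(Q/\langle p\rangle^m)$, where the target denotes truncated Witt vectors, lies in $[\langle p\rangle]^nW_n(Q)$. This ideal is contained in $(\vartheta)$. The same holds for $Q_0$, and $Q_0/\langle p\rangle^m=Q/\langle p\rangle^m$. Hence $C/p^nC=W_n(Q_0)/(\vartheta)$.

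The functor $W_n$ from perfect rings to $\Z/p^n$-algebras is left adjoint to the Fontaine ring functor, so it preserves pushouts. By (a) we obtain
$$
C/p^nC\simeq W_n(T')\otimes_{W_n(A')}R^+/p^nR^+.
$$
Purity now follows from Proposition \ref{Witt}. The case $n=1$ and Lemma \ref{T} give the solution of \eqref{system}.
\end{proof}

\section{Uniform annihilators of Tor}

In this section $R$ is an excellent domain of finite dimension, and $0\ne c\in R$ is such that $R[1/c]$ is regular. We let $(\cO,\fn)$ range over the completions $\widehat{R_\fp}$ at all primes $\fp$. These rings are reduced and equidimensional. Put $d=\dim\cO$ and let $E$ be the injective hull of $\cO/\fn$. Let $D$ be the dualizing complex of $\cO$, normalized by $\mathrm R\Gamma_\fn(D)\simeq E[-d]$.

The passage from strong generation to uniform annihilators in the next lemma is a known device; compare Iyengar and Takahashi \cite{IT}.

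\begin{Lemma}\label{factor}
There are integers $n_1,n_2$, independent of $\fp$, such that the following hold in the derived category of $\cO$.
\begin{enumerate}
\item[$\mathrm{(1)}$] For each $\cO$-module $L$ of finite length, $c^{n_1}\id_L$ factors through a bounded complex of finite free modules concentrated in cohomological degrees $\le0$.
\item[$\mathrm{(2)}$] The map $c^{n_2}\id_\cO$ factors through a finite direct sum of copies of $D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1): Let $G$ and $r$ be as in Theorem \ref{inputs}. Truncating a free resolution of $G$ gives, for large $j$, a triangle $F\to G\to M[j]$ with $F$ perfect and $M$ a module. The complex $G[1/c]$ is perfect, so for large $j$ the second map vanishes after inverting $c$. Hence $c^a\id_G$ factors through $F$ for some $a$.

Thus $c^a$ annihilates $G$ in the Verdier quotient of $D^b(R)$ by the perfect complexes. The product of annihilators of two terms of a triangle annihilates the third. So $c^{ar}$ annihilates every object of this quotient. Equivalently, $c^{ar}\id_K$ factors through a perfect complex for every $K\in D^b(R)$. Put $n_1=ar$.

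Write $L=L_0\otimes_R\cO$ with $L_0$ a finite $R$-module. Then $c^{n_1}\id_L$ factors through a bounded complex $F'$ of finite free $\cO$-modules. The map $F'\to L$ lifts to a resolution of $L$ by finite free modules. The lift lands in the subcomplex formed by finitely many initial terms of the resolution, and this subcomplex has the required form.

(2): Let $R'$ be a faithfully flat \'etale $R$-algebra with a dualizing complex $D'$. If $\fp'$ lies over $\fp$, then $\cO'=\widehat{R'_{\fp'}}$ is finite \'etale over $\cO$. In particular the local rings of $R'$ are catenary and equidimensional. So, after shifting $D'$ on each connected component, we may assume that the local cohomology of $D'_{\fp'}$ sits in degree $\operatorname{ht}\fp'$ for every $\fp'$.

Since $R'[1/c]$ is regular, $D'[1/c]$ is then an invertible module in degree zero. Hence $R'[1/c]$ is a direct summand of $D'[1/c]^{\oplus t}$ for some $t$. Clearing denominators, we get maps $R'\to D'^{\oplus t}\to R'$ whose composite is a power $c^{n_2}$.

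Now tensor with $\cO'$. The complex $D'\otimes_{R'}\cO'\simeq D\otimes_\cO\cO'$ is, over $\cO$, a finite direct sum of copies of $D$. Since $\cO$ is a direct summand of $\cO'$, assertion (2) follows.
\end{proof}

\begin{Proposition}\label{Tor}
Put $\nu=n_1+n_2$. Let $B$ be any $\cO$-module with $H^j_\fn(B)=0$ for $j<d$. Then
$$
c^\nu\cdot\Tor_i^\cO(L,B)=0
$$
for all $i\ge1$ and all $\fn$-power torsion modules $L$.
\end{Proposition}

\begin{proof}
Since $\cO$ is complete, $D\simeq\RHom(\mathrm R\Gamma_\fn(\cO),E)[-d]$. By adjunction,
$$
\RHom(B,D)\simeq\RHom(\mathrm R\Gamma_\fn(B),E)[-d]\simeq\Hom(H^d_\fn(B),E),
$$
which is concentrated in degree zero.

Let $L$ have finite length, and let $F$ be the complex given by Lemma \ref{factor}(1). By Lemma \ref{factor}(2), the map $c^\nu\id_L$ factors as
$$
L\longrightarrow F\longrightarrow(F\otimes D)^{\oplus t}\longrightarrow F\longrightarrow L.
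$$
The complex $\RHom(B,F\otimes D)\simeq F\otimes\RHom(B,D)$ has no cohomology in positive degrees. So $c^\nu$ kills $\Ext^i(B,L)$ for $i\ge1$.

The Matlis dual of $\Tor_i(L,B)$ is $\Ext^i(B,\Hom(L,E))$. This proves the assertion for modules of finite length. The general case follows by taking direct limits.
\end{proof}

\section{Statement and proof of the main theorems}

\begin{Theorem}\label{Main1}
Let $(R,\fm)$ be a Noetherian local ring of dimension $d\ge3$.
\begin{enumerate}
\item[$\mathrm{(1)}$] If $x_1,x_2,x_3$ is part of a system of parameters, then $S_R$ is pure over $R$ and is not a seed. If $R$ is complete, then $R\to S_R$ splits as a map of $R$-modules.
\item[$\mathrm{(2)}$] If $R$ is a complete domain of characteristic $p$ (respectively, of mixed characteristic), there is a perfect (respectively, perfectoid) $R^+$-algebra $C$ which is solid over $R$ and is not a seed, such that $R^+/p^nR^+\to C/p^nC$ is pure for all $n$.
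\end{enumerate}
\end{Theorem}

\begin{proof}
(1): Purity is Corollary \ref{universal}, and the splitting follows from Lemma \ref{pure}. If $S_R$ were a seed, then \eqref{system} would have a solution in a balanced big Cohen-Macaulay algebra. This contradicts Lemma \ref{obstruction}.

(2): Suppose first that $R$ has characteristic $p$. Map $A'$ to $R^+$ by sending the $x_i$ to part of a system of parameters of $R$, and put $C=T'\otimes_{A'}R^+$. This ring is perfect. It is pure over $R^+$ by the case $n=1$ of Proposition \ref{Witt}. It receives a map from $S_R$ by Lemma \ref{T}, so it is not a seed.

In mixed characteristic, let $p,y_2,y_3$ be part of a system of parameters of $R$, and choose $y_1\in R^+$ with $y_1^6=p$. Let $C$ be given by Proposition \ref{untilt}. Suppose that $C$ maps to a balanced big Cohen-Macaulay $R$-algebra $B$. Then $p,y_2,y_3$ is regular on $B$ in every order, and hence so is $y_1,y_2,y_3$. But \eqref{system} has a solution in $B/pB=B/y_1^6B$. This contradicts Lemma \ref{obstruction}.

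In both cases, $H^d_\fm(R^+)$ is the union of its $p^n$-torsion submodules. By purity it injects into $H^d_\fm(R^+)\otimes_{R^+}C=H^d_\fm(C)$. Thus $H^d_\fm(C)\ne0$, and $C$ is solid by Theorem \ref{solid}.
\end{proof}

We recall the terminology for the second theorem. Let $M$ be any module over a reduced Noetherian ring $R$ of characteristic $p$. An element $\eta\in M$ lies in the tight closure $0^*_M$ if, for some nonzerodivisor $b\in R$, we have $\eta\otimes b^{1/q}=0$ in $M\otimes_RR^{1/q}$ for all large $q=p^e$. A \textit{big test element} is a nonzerodivisor which kills $0^*_M$ for every $M$. It is \textit{completely stable} if it remains a big test element in every $R_\fp$ and every $\widehat{R_\fp}$.

\begin{Theorem}\label{Main2}
Let $R$ be an excellent domain of finite dimension, and let $0\ne c\in R$ be such that $R[1/c]$ is regular. Put $N=\nu(k+1)$, with $\nu$ as in Proposition \ref{Tor} and $k$ as in Theorem \ref{inputs}.
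\begin{enumerate}
\item[$\mathrm{(1)}$] Let $\cO=\widehat{R_\fp}$. Let $B$ be a big Cohen-Macaulay $\cO$-algebra such that $B/\fq B$ is solid over $\cO/\fq$ for every minimal prime $\fq$. Then $\varphi(1)=c^N$ for some $\varphi\in\Hom_\cO(B,\cO)$.
\item[$\mathrm{(2)}$] In characteristic $p$, the element $c^N$ is a completely stable big test element.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\cO$ and $B$ be as in (1). Let $0\ne\eta\in E$ and put $I=\operatorname{Ann}\eta$, an $\fn$-primary ideal. We make two observations.

(i) \textit{If $z\in B$ and $\eta\otimes z=0$ in $E\otimes B$, then $c^\nu z\in IB$.} This follows from Proposition \ref{Tor} and the exact sequence
$$
\Tor_1^\cO(E/\cO\eta,B)\longrightarrow B/IB\longrightarrow E\otimes B.
$$

(ii) \textit{If $b\in\cO$ is a nonzerodivisor and $bc^{\nu j}\in I^jB$ for infinitely many $j$, then $c^N\eta=0$.} Let $\fq$ be a minimal prime of $\cO$. There is a nonzero linear map $\psi:B\to\cO/\fq$. After composing it with multiplication by an element of $B$, we may assume that $\psi(1)\ne0$. Then $\psi(1)bc^{\nu j}\in I^j(\cO/\fq)$ for infinitely many $j$. By the valuative criterion, $c^\nu$ is integral over $I$ modulo $\fq$. As this holds for all $\fq$, we have $c^\nu\in\overline I$.

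Since $I$ is $\fn$-primary, $I=J\cO$ for an ideal $J$ of $R$. By faithful flatness, $c^\nu\in\overline{JR_\fp}$. Theorem \ref{inputs}(3) now gives $c^N\in\overline{J^{k+1}}R_\fp\subseteq JR_\fp\subseteq I$, which proves (ii).

(1): Suppose that $\eta\otimes1=0$. By (i), $c^{\nu j}\in I^jB$ for all $j$. By (ii), $c^N\eta=0$. So $c^N$ kills the kernel of $E\to E\otimes B$, and Lemma \ref{pure}(2) provides $\varphi$.

(2): Take $B=\prod_\fq(\cO/\fq)^+$, the product over the minimal primes of $\cO$. This algebra satisfies the hypotheses of (1) by \cite{HH92}, and it contains every $\cO^{1/q}$. Let $\eta\in0^*_E$, with multiplier $b$. By (i), $c^\nu b^{1/q}\in IB$, and so $bc^{\nu q}\in I^qB$ for all large $q$. By (ii), $c^N\eta=0$. Thus $c^N$ kills $0^*_E$ over every $\cO$.

Finally, let $M$ be a module over $R$, $R_\fp$ or $\widehat{R_\fp}$, and suppose that $\eta\in0^*_M$ has $c^N\eta\ne0$. There is a linear map from $M$ to the injective hull $E$ of the residue field at some maximal ideal, which does not kill $c^N\eta$. The completion at that maximal ideal is one of the rings $\cO$, and nonzerodivisors remain nonzerodivisors in it. So the image of $\eta$ lies in $0^*_E$ over $\cO$. This is a contradiction.
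\end{proof}

\section{Concluding remarks}

Pure maps are the coverings for the canonical topology on affine schemes. Andr\'e and Fiorot \cite{AF} compared this topology with the fpqc topology, and related the comparison to big Cohen-Macaulay algebras. Over a regular base, Theorem \ref{Main1} gives a complete answer.

\begin{Corollary}
Let $R$ be a regular Noetherian ring. Every pure $R$-algebra maps to a faithfully flat $R$-algebra if and only if $\dim R\le2$.
\end{Corollary}

\begin{proof}
Suppose that $R$ has a prime $\fp$ of height three. Choose $x_1,x_2,x_3\in R$ which form a system of parameters of $R_\fp$. Then $S_R$ is pure by Corollary \ref{universal}. If it mapped to a faithfully flat algebra $B$, then $B_\fp$ would contradict Lemma \ref{obstruction}.

Suppose that $\dim R\le2$ and that $S$ is pure over $R$. For each maximal ideal $\fm$, the algebra $S\otimes_R\widehat{R_\fm}$ is solid by Lemma \ref{pure}. By Theorem \ref{solid} it maps to a balanced big Cohen-Macaulay algebra $B(\fm)$, which is faithfully flat over the regular ring $\widehat{R_\fm}$. Since $R$ is Noetherian, the $S$-algebra $\prod_\fm B(\fm)$ is faithfully flat over $R$.
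\end{proof}

Theorem \ref{Main1} also shows that no other linear condition can replace solidity. Let $R$ be complete of dimension at least three, and write $S_R=R\oplus M$ as a module. The square-zero extension $R\ltimes M$ maps onto $R$, so it is a seed. It is isomorphic to $S_R$ by an $R$-linear map preserving $1$. Hence being a seed is not a property of the underlying module together with its unit element.

In the last section of \cite{Sh}, an algebra is shown to be a seed under two hypotheses. The parameters must be almost regular on it, and the ideal they generate must omit some fractional power of $p$. The perfectoid algebra $C$ of Theorem \ref{Main1} satisfies the second hypothesis in a strong form, since every ideal of $R^+$ containing a power of $p$ is contracted from $C$. So the first hypothesis cannot be dropped, even for algebras obtained from the Fontaine ring by Witt vectors.

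We leave two problems open. One is to find an intrinsic description of seeds in dimension at least three; by the above, it has to involve the multiplication. The other is to remove the hypothesis of finite Krull dimension from Theorem \ref{Main2}, which our proof needs for Theorem \ref{inputs}.

\end{document}
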